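# Derivation of Dynamical Mean-field Theory for Fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that dynamical mean-field theory (DMFT) is exact for the Hubbard model on $\mathbb Z^d$ in the limit $d\to\infty$. The density and the on-site interaction are fixed and arbitrary. Our first result concerns the evolution of the Fermi sea: for all times, the local correlation functions and the reduced density matrix converge to those given by the unique solution of the time-dependent DMFT equations. Our second result concerns equilibrium: at every positive temperature, each limit of periodic Gibbs states is a mixture of solutions of the site-dependent DMFT equations. At high temperature or weak coupling the solution is unique and homogeneous. The proofs rest on a Lieb–Robinson bound for double commutators that is uniform in the dimension.

# Part I. Background and Presentation of Main Results

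## 1 Introduction

Petrat [23] asked for mean-field limits of fermions at fixed density whose dynamics is neither free nor semiclassical, with electrons in molecules and solids in mind. He derived the Hartree equations for weak long-range forces. In that regime the wave function stays close to a Slater determinant.

Electrons in narrow bands interact too strongly for such a description. Their basic model is the Hubbard Hamiltonian

$$H=\frac1{\sqrt{2d}}\sum_{|x-y|=1}\sum_\sigma c^*_{x\sigma}c_{y\sigma}-\mu\sum_{x,\sigma}n_{x\sigma}+U\sum_xn_{x\uparrow}n_{x\downarrow},\qquad x,y\in\mathbb Z^d. \tag{1.1}$$

The standard mean-field theory for (1.1) is DMFT [1, 17]. It replaces the lattice by one interacting site, the *impurity*, coupled to a self-consistent Gaussian fermion field. Its justification is the claim, going back to Metzner and Vollhardt [20] and Georges and Kotliar [16], that it becomes exact as $d\to\infty$. We prove this claim for the dynamics and for thermal equilibrium.

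**Structure of the paper.** Section 2 explains the scaling and discusses earlier work. Section 3 contains the equations, the theorems and an outline of the proofs. The proofs are in Part II.

## 2 The Physics: Fermions in High Dimension

### 2.1 Scaling and Fluctuations

The factor $(2d)^{-1/2}$ keeps the kinetic energy per particle of order one, so that it competes with the interaction. Its sign can be changed by a gauge transformation.

A site $x$ feels the other sites through $(2d)^{-1/2}\sum_{y\sim x}c_y$. This field has mean zero and variance of order one. In [23] the fluctuations around the mean field have to be small. Here they are the entire effect of the environment, and the task is to show that they are Gaussian and to find their covariance.

### 2.2 Literature

The Hartree–Fock approximation has been derived in [23], in the semiclassical scaling in [2], and for extended dense gases in [14]. For singular forces see [8, 24]. In all these regimes, correlations are negligible to leading order. Farhat, Périce and Petrat [11] derived the mean-field dynamics of the Bose–Hubbard model for $d\to\infty$. There the hopping is of order $1/d$ and the limiting field does not fluctuate.

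For fermions, locality of the self-energy was found order by order in perturbation theory [20, 21]. The reduction to an impurity problem is due to [3, 16], and its time-dependent form is developed in [9, 13]. The cavity derivation in [17] is likewise based on counting powers of $d$ in a formal expansion. Mathematical work on DMFT includes the structure of impurity self-energies [19] and the solvability of an approximate version of the equations [6]. We know of no earlier nonperturbative proof that (1.1) converges to DMFT.

## 3 Mathematical Results

### 3.1 The Model

We allow $\ell$ modes per site and write $c_{x\sigma}=(\gamma_x^{2\sigma-1}+i\gamma_x^{2\sigma})/\sqrt2$. The $\gamma^a_x$ are self-adjoint, with $\{\gamma_x^a,\gamma_y^b\}=\delta_{xy}\delta_{ab}$. Green functions are then $2\ell\times2\ell$ matrices, which leaves room for magnetic and superconducting order.

Let $\theta=(2d)^{-1/2}$, and let $T$ be $\theta$ times the adjacency matrix of $\mathbb Z^d$. We consider

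$$H=\sum_{x,y,\sigma}(T-\mu)_{xy}c^*_{x\sigma}c_{y\sigma}+\sum_xW_x,$$

where $W$ is any even self-adjoint one-site operator that does not depend on $d$. In Section 3.2 it may depend continuously on time.

We write $[\cdot,\cdot\}$ for the graded commutator and set $\partial_x^aA=[\gamma_x^a,A\}$ and $j^a=\partial^aW$. The infinite-volume Heisenberg evolution $\alpha_t$ exists [22] and satisfies

$$i\tfrac{d}{dt}\alpha_t(\gamma_x)=\alpha_t\big((h\gamma)_x+j_x\big),\qquad h=h_d=(T-\mu)J,\qquad J=\bigoplus_{\sigma=1}^\ell\begin{pmatrix}0&i\\-i&0\end{pmatrix}. \tag{3.1}$$

The symbol of $T$ is $\varepsilon(q)=2\theta\sum_i\cos q_i$. Its law $\rho_d$ under the normalized measure $dq$ converges, with all moments, to the standard Gaussian measure $\rho$.

A *history* is a formal product $A=o_1(t_1)\cdots o_n(t_n)$ of one-site operators. On the lattice it stands for $A_x=\alpha_{t_1}(o_{1,x})\cdots\alpha_{t_n}(o_{n,x})$.

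### 3.2 Main Theorem for the Dynamics

Let $n:\mathbb R\to[0,1]$ have finitely many discontinuities. The initial state $\omega_d$ is the gauge-invariant quasi-free state with one-particle density matrix $n(T)$. Equivalently,

$$\omega_d(\gamma_x^a\gamma_y^b)=\Gamma(T)^{ab}_{xy},\qquad \Gamma(\varepsilon)=\tfrac12+\big(\tfrac12-n(\varepsilon)\big)J.$$

The choice $n=1_{(-\infty,\varepsilon_F]}$ gives the Fermi sea.

**Kernels.** A *kernel* $A$ consists of continuous matrix functions $A^\delta(t)$, $A^>(t,s)$ and $A^<(t,s)$ for $t,s\ge0$. It is *regular* if $A^\delta=0$. Put $A^-=A^>-A^<$. Convolution along the Keldysh contour is the associative product given by $(A*B)^\delta=A^\delta B^\delta$ and

$$\begin{aligned}(A*B)^\gtrless(t,s)={}&A^\delta(t)B^\gtrless(t,s)+A^\gtrless(t,s)B^\delta(s)\\&+\int_0^tA^-(t,r)B^\gtrless(r,s)\,dr-\int_0^sA^\gtrless(t,r)B^-(r,s)\,dr.\end{aligned} \tag{3.2}$$

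For regular $A$, the kernel $1+A$ is invertible (Section 4.1). Two vectors $X(t),Y(s)$ of odd operators define the regular kernel

$$\langle\!\langle X,Y\rangle\!\rangle^>_{ab}(t,s)=-i\langle X^a(t)Y^b(s)\rangle,\qquad \langle\!\langle X,Y\rangle\!\rangle^<_{ab}(t,s)=i\langle Y^b(s)X^a(t)\rangle .$$

**The impurity.** A *Gaussian family* is a family of fields $\mathsf a(f_i)+\mathsf a^*(f_i)$ on a fermionic Fock space, considered in the vacuum. Every positive semidefinite covariance is realized by such a family, and its moments are given by Wick's rule.

A *Weiss field* is a kernel $\mathcal G=\langle\!\langle\phi,\phi\rangle\!\rangle$, where $\phi^a(t)$ is a Gaussian family with $\{\phi^a(t),\phi^b(t)\}=\delta_{ab}$. For a one-site operator $o$, let $o^0(t)$ be the result of substituting $\phi(t)$ for $\gamma$, and set

$$o(t)=V_t\,o^0(t)V_t^*,\qquad \dot V_t=iV_tW^0(t),\qquad V_0=1. \tag{3.3}$$

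This defines $\langle A\rangle_{\mathcal G}$ for every history. For an odd one-site operator $o$, or a vector of them, let $S_o$ be the kernel with $S_o^\delta(t)=(\langle(\partial^bo)(t)\rangle)_b$ and regular part $-\langle\!\langle o,j\rangle\!\rangle$. The Green function and the self-energy of the impurity are

$$G=\langle\!\langle\gamma,\gamma\rangle\!\rangle,\qquad \Sigma=S_j*(1+\mathcal G*S_j)^{-1}.$$

They obey Dyson's equation $G=\mathcal G+\mathcal G*\Sigma*G$ (Lemma 5.2).

**Self-consistency.** Let $g_\varepsilon$ be the free Green function, that is, the regular kernel with

$$g^>_\varepsilon(t,s)=-ie^{-i(t-s)(\varepsilon-\mu)J}\Gamma(\varepsilon),\qquad g^<_\varepsilon(t,s)=ie^{-i(t-s)(\varepsilon-\mu)J}(1-\Gamma(\varepsilon)).$$

The time-dependent DMFT equations for the unknown $\mathcal G$ are

$$G=\int G_\varepsilon\,\rho(d\varepsilon),\qquad G_\varepsilon=g_\varepsilon+g_\varepsilon*\Sigma*G_\varepsilon . \tag{3.4}$$

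**Theorem 3.1.** *Exactly one Weiss field $\mathcal G$ solves (3.4) on $[0,\infty)$. As $d\to\infty$, the following hold.*

*(a) $\omega_d(A_x)\to\langle A\rangle_{\mathcal G}$ for every history $A$ with nonnegative times.*

*(b) The Fourier transform of the lattice Green function $\mathbf G_{xy}=\langle\!\langle\gamma_x,\gamma_y\rangle\!\rangle$ satisfies, for all $t,s\ge0$,*

$$\int\big|\widehat{\mathbf G}^\gtrless(q;t,s)-G^\gtrless_{\varepsilon(q)}(t,s)\big|^2\,dq\to0 .$$

**Remarks.**

1. For $t=s$, part (b) gives convergence of the reduced one-particle density matrix in Hilbert–Schmidt norm and trace norm per site. These correspond to the norms used in [23].

2. The limit differs from Hartree–Fock theory. Take (1.1) and the Fermi sea, and put $\bar n=\int n\,d\rho$ and $E=\varepsilon_3+\varepsilon_4-\varepsilon_1-\varepsilon_2$. Expanding (3.3) gives, at time $t$,
$$\langle(n_\uparrow-\bar n)(n_\downarrow-\bar n)\rangle=-2U\int_{\varepsilon_1,\varepsilon_2<\varepsilon_F<\varepsilon_3,\varepsilon_4}\frac{1-\cos Et}{E}\,d\rho^{\otimes4}+O(U^2).$$
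Under the Hartree–Fock evolution this quantity stays zero.

### 3.3 Main Theorems for Equilibrium

Fix $0<\beta<\infty$. A *Weiss measure* is a positive semidefinite matrix-valued measure $m$ on $\mathbb R$ with $m(-B)=m(B)^{\mathsf T}$, whose moments of order $0,1,2$ are $1$, $-\mu J$ and $1+\mu^2$.

Let $\mathcal C_m$ be the Clifford C\*-algebra generated by self-adjoint elements $\phi^a(t)$, $t\in\mathbb R$, with

$$\{\phi^a(t),\phi^b(s)\}=\int e^{-i\varepsilon(t-s)}\,m^{ab}(d\varepsilon).$$

Perturb the time shift by $W^0(0)$, as in (3.3). This is an Anderson impurity model. It has a unique even $\beta$-KMS state $\langle\cdot\rangle_m$ (Lemma 5.4). For $\operatorname{Im}z>0$ set

$$\mathcal G_m(z)=\int\frac{m(d\varepsilon)}{z-\varepsilon},\qquad G^{ab}_m(z)=-i\int_0^\infty e^{izt}\langle\{\gamma^a(t),\gamma^b\}\rangle_m\,dt,\qquad \Sigma_m=\mathcal G_m^{-1}-G_m^{-1}.$$

The homogeneous DMFT equation is

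$$G_m(z)=\int\big(z-(\varepsilon-\mu)J-\Sigma_m(z)\big)^{-1}\rho(d\varepsilon). \tag{3.5}$$

To allow for ordered phases we let $m$ depend on the site. Regard $\mathbb Z^D$ as a subset of $\mathbb Z^d$ for $D\le d$, and put $\mathbb Z^\infty=\bigcup_D\mathbb Z^D$.

**Theorem 3.2.** *Let $\beta$, $\mu$ and $W$ be arbitrary. Let $\omega_d$ be even $\beta$-KMS states that are invariant under translations and permutations of the axes. Every sequence $d\to\infty$ has a subsequence for which there is a random family $(m_x)_{x\in\mathbb Z^\infty}$ of Weiss measures with the following properties.*

*(a) For distinct sites $x_1,\dots,x_r$ and even histories $A^1,\dots,A^r$,*

$$\omega_d\big(A^1_{x_1}\cdots A^r_{x_r}\big)\to\mathbb E\prod_{i=1}^r\langle A^i\rangle_{m_{x_i}} .$$

*(b) Let $\boldsymbol\Sigma(z)$ be multiplication by $\Sigma_{m_y}(z)$ at each site $y$. For all $x$ and $\operatorname{Im}z>0$,*

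$$G_{m_x}(z)=\lim_{D\to\infty}\big[(z-h_D-\boldsymbol\Sigma(z))^{-1}\big]_{xx}\quad\text{in probability}. \tag{3.6}$$

**Theorem 3.3.** *There is $c>0$, depending only on $\ell$, such that the following holds if $\beta\le c$ or $\beta\|W\|\le c$. Equation (3.5) has exactly one solution $m$. In Theorem 3.2, almost surely $m_x=m$ for all $x$, and the whole sequence converges.*

**Remarks.**

3. Every thermodynamic limit of Gibbs states with periodic boundary conditions satisfies the hypotheses. No clustering property is assumed.

4. Equation (3.6) is the site-dependent, or real-space, DMFT equation. It reduces to (3.5) when $m_x$ is constant. At low temperature one expects antiferromagnetic and even incommensurate order [12], so (3.5) alone should not suffice there.

### 3.4 Outline of the Proof

We use the cavity idea of [16, 17], switching off the interaction at one site $x$. Lieb–Robinson bounds [18] and their extension to multiple commutators [5] are usually summed in $\ell^1$, which is useless as $d\to\infty$. However, their kernel $e^{tT}\delta_0$ stays bounded in $\ell^2$ and is small away from the origin. It follows that the cavity field at $x$ has almost central anticommutators, in operator norm and at all times.

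For quasi-free initial states, we deduce Wick's rule by a fermionic version of the second-order Poincaré argument [7]. In equilibrium, we decompose the limiting state over the central anticommutators, as is done for mean-field spin systems [10]. In each component the KMS condition forces Wick's rule, by Gaudin's argument [15]. This step works at every temperature. A linear response identity then shows that the self-energy is local, and the Heisenberg equation gives the self-consistency.

### 3.5 Outlook

We give no convergence rates, and Theorem 3.2 does not say which solutions of (3.6) occur at low temperature. Ground states and the evolution of interacting Gibbs states under a different Hamiltonian also remain open.

# Part II. Proof of Main Results

## 4 Notation and Preliminaries

### 4.1 Notation and Basic Inequalities

Constants $C$ may depend on $\ell$, $\mu$, $W$ and a bounded time interval, but never on $d$. We often suppress component indices. We write $|x|=\sum|x_i|$, $x!=\prod|x_i|!$, $\gamma(f)=\sum f(x)\gamma_x$, and $\star$ for lattice convolution.

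Let $k_\lambda=e^{\lambda T}\delta_0$. This is the product over the axes of $\sum_l(\lambda\theta)^{|x_i|+2l}/(l!\,(|x_i|+l)!)$. Hence

$$\frac{(\lambda\theta)^{|x|}}{x!}\le k_\lambda(x)\le e^{\lambda^2/2}\,\frac{(\lambda\theta)^{|x|}}{x!}. \tag{4.1}$$

Moreover $k_\lambda\star k_{\lambda'}=k_{\lambda+\lambda'}$, $\|k_\lambda\|_2^2=k_{2\lambda}(0)$ and $Tk_\lambda\le k_{\lambda+1}$. The letter $k$ will denote a function $Ck_\lambda$, where $C$ and $\lambda$ are independent of $d$ and may change at each occurrence. With this convention,

$$k\star k\le k,\qquad Tk\le k,\qquad \|k\|_2\le C,\qquad k(x)\le C\theta\quad(x\ne0). \tag{4.2}$$

Odd operators $o_x$ at different sites anticommute. Splitting into self-adjoint parts and squaring gives

$$\Big\|\sum_xf(x)o_x\Big\|\le C\|f\|_2\,\sup_x\|o_x\|. \tag{4.3}$$

For a kernel, let $\|A\|_t$ be the supremum of its components over times in $[0,t]$. Then $\|A*B\|_t\le C\|A\|_t\|B\|_t$. If $A$ is regular, $(A^{*n})^\gtrless$ is a sum of $n$ integrals over products of two simplices, so

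$$\|A^{*n}\|_t\le(4t)^{n-1}\|A\|_t^n/(n-1)! .$$

Thus $(1+A)^{-1}$ exists, and it is bounded and Lipschitz on bounded sets of such $A$. If $A$ and $A'$ are regular, then all time arguments of $B$ are integrated in $A*B*A'$, and

$$\|A*B*A'\|_t\le C\|A\|_t\|A'\|_t\int_0^t\|B\|_s\,ds. \tag{4.4}$$

### 4.2 Commutator Bounds

For $X\subset\mathbb Z^d$, let $\alpha^X_t$ be the evolution with $W_u$ omitted for $u\in X$. We abbreviate $\alpha^x=\alpha^{\{x\}}$.

**Lemma 4.1.** *Let $E$ be even or odd, with $\|[E,\gamma_u\}\|\le f(u)$ for all $u$. Then*

$$\|[E,\alpha^X_t\gamma_x\}\|\le(k\star f)(x), \tag{4.5}$$

$$\|[E,\{\alpha^X_t\gamma_x,\gamma_y\}]\|\le\sum_{u\notin X}k(x-u)\,k(u-y)\,(k\star f)(u). \tag{4.6}$$

*Proof.* Let $p_x(t)$ be the left side of (4.5), maximized over components. The operator $j_x$ is a polynomial in $\gamma_x$. So (3.1) and the graded Leibniz rule give

$$p(t)\le f+\int_0^t(T+C)p(s)\,ds.$$

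Iteration yields $p(t)\le e^{t(T+C)}f$. The remainder vanishes because, for fixed $d$, the operator $T$ is bounded on $\ell^\infty$. This proves (4.5). In particular, $p'_x(t):=\|\{\alpha^X_t\gamma_x,\gamma_y\}\|\le k(x-y)$.

Let $q_x(t)$ be the left side of (4.6). The canonical relations give $q(0)=0$. Apply both derivations to (3.1). In $\alpha_t^X(j_x)$ they act either on the same factor or on two different factors. This term is absent for $x\in X$. Therefore

$$q(t)\le\int_0^t\big[(T+C)q+C\,1_{X^c}\,p\,p'\big](s)\,ds .$$

Iteration gives (4.6). Negative times are treated in the same way. ∎

The full and cavity evolutions are related by

$$\alpha_t=V_t\,\alpha_t^x(\cdot)\,V_t^*,\qquad \dot V_t=iV_t\,\alpha_t^x(W_x)=i\alpha_t(W_x)V_t. \tag{4.7}$$

This is (3.3) with the *cavity field* $\phi_x(t)=\alpha_t^x(\gamma_x)$ in place of $\phi(t)$. Both Dyson series for $V_t$ converge uniformly in $d$.

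## 5 The Impurity Problem

### 5.1 Linear Response

**Lemma 5.1.** *Let $\delta$ be the graded commutator with an odd operator. Suppose that $N^b(s)=\delta\phi^b(s)$ commutes with all $\phi^a(r)$. Then, for odd one-site $o$,*

$$\delta o(t)=\sum_b(\partial^bo)(t)N^b(t)+i\sum_b\int_0^t\{o(t),j^b(s)\}N^b(s)\,ds. \tag{5.1}$$

*For the cavity field, (5.1) holds up to $O(\theta)$ in norm if $N=O(1)$ and $[N,\phi_x]=O(\theta)$.*

*Proof.* Put $Y_t=\delta(V_t)V_t^*$. Since $V_t$ is even and unitary,

$$\delta o(t)=V_t\,\delta(o^0(t))\,V_t^*+\{Y_t,o(t)\},\qquad \dot Y_t=iV_t\,\delta(W^0(t))\,V_t^* .$$

The Leibniz rule gives $\delta(o^0(t))=\sum_b(\partial^bo)^0(t)N^b(t)$, and likewise for $W$. Commuting $N$ through $V$ proves (5.1). For the cavity field each of these commutations costs $O(\theta)$. ∎

If $\psi$ is odd and has scalar anticommutators with $\phi$, then differentiating $V_r\psi V_r^*$ gives

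$$V_s\psi V_s^*=\psi-i\sum_b\int_0^s\{\psi,\phi^b(r)\}\,j^b(r)\,dr. \tag{5.2}$$

### 5.2 The Time-dependent Problem

**Lemma 5.2.** *Let $(\phi,\psi)$ be a continuous Gaussian family, with $\phi$ as in Section 3.2, and put $\Psi(s)=V_s\psi(s)V_s^*$. Then*

$$\langle\!\langle j,\Psi\rangle\!\rangle=\Sigma*\langle\!\langle\gamma,\Psi\rangle\!\rangle,\qquad G=\mathcal G+\mathcal G*\Sigma*G. \tag{5.3}$$

*Moreover, $G$, $\Sigma$ and the expectations of histories in $[0,t]$ are bounded Lipschitz functions of $\mathcal G$ for the norm $\|\cdot\|_t$.*

*Proof.* Write a component of $\psi(s)$ as $\mathsf a(f)+\mathsf a^*(f)$. Then $\langle o(t)\psi(s)\rangle=\langle\delta o(t)\rangle$ for $\delta=[\mathsf a^*(f),\cdot\}$, and $N(r)=\langle\phi(r)\psi(s)\rangle$. For the opposite order use $\mathsf a(f)$. Inserting (5.1) and (5.2) and comparing with (3.2), we obtain

$$\langle\!\langle o,\Psi\rangle\!\rangle=S_o*\langle\!\langle\phi,\psi\rangle\!\rangle. \tag{5.4}$$

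In particular, $\langle\!\langle j,\gamma\rangle\!\rangle=S_j*\mathcal G$.

Now exchange the two contour arguments and transpose the matrices. This operation reverses products. It sends $\langle\!\langle X,Y\rangle\!\rangle$ to $-\langle\!\langle Y,X\rangle\!\rangle$ and $S_j$ to $-S_j$. Hence $S_\gamma=1+\mathcal G*S_j$, so $S_j=\Sigma*S_\gamma$. Both identities in (5.3) now follow from (5.4).

Moments of $\phi$ are Pfaffians and are bounded by $1$. The set of Weiss fields is convex, and the derivative of a moment with respect to one covariance entry is, up to sign, a smaller moment. Thus moments of order $n$ for $\mathcal G$ and $\mathcal G'$ differ by at most $n^2\|\mathcal G-\mathcal G'\|_t$. Summing the Dyson series and using Section 4.1 proves the last claim. ∎

**Lemma 5.3.** *Equation (3.4) has at most one solution.*

*Proof.* For two solutions, $G_\varepsilon-G'_\varepsilon=G_\varepsilon*(\Sigma-\Sigma')*G'_\varepsilon$. The kernels $G_\varepsilon$ are bounded uniformly in $\varepsilon$. Dyson's equation gives

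$$\mathcal G-\mathcal G'=(1+G*\Sigma)^{-1}*\big[G-G'-G*(\Sigma-\Sigma')*G'\big]*(1+\Sigma'*G')^{-1}.$$

By (3.4), (4.4) and Lemma 5.2, $\|\mathcal G-\mathcal G'\|_t\le C\int_0^t\|\mathcal G-\mathcal G'\|_s\,ds$. Gronwall's lemma applies. ∎

### 5.3 The Thermal Problem

We use two facts from Araki's perturbation theory [4, Section 5.4.1].

- A bounded inner perturbation of a C\*-dynamics induces a bijection between the sets of $\beta$-KMS states. It is given by the normalized imaginary-time Dyson series.
- In a KMS state, an imaginary-time ordered correlation of $A_1,\dots,A_n$ at times in $[0,\beta]$ is bounded by $\prod\|A_i\|$.

For odd one-site $o$, define the row vector $S_o(z)$ by

$$S_o^b(z)=\langle\partial^bo\rangle_m+i\int_0^\infty e^{izt}\langle\{o(t),j^b\}\rangle_m\,dt .$$

**Lemma 5.4.** *The impurity model has a unique even $\beta$-KMS state. Furthermore,*

$$S_\gamma=1+\mathcal G_mS_j,\qquad S_j=\Sigma_mS_\gamma, \tag{5.5}$$

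$$\Sigma_m(z)=\Sigma^\infty+\int\frac{\sigma(d\varepsilon)}{z-\varepsilon}, \tag{5.6}$$

*where $\Sigma^\infty$ is Hermitian, $\sigma\ge0$, $|\Sigma^\infty|\le C\|W\|$ and $|\sigma(\mathbb R)|\le C\|W\|^2$.*

*Proof.* Let $\mathfrak h$ be the closed span of the $\phi^a(t)$, with scalar product $\{A^*,B\}$. Write the time shift on $\mathfrak h$ as $e^{-it\mathcal L_0}$. For $W=0$, analytic $A\in\mathfrak h$ and an odd monomial $B$, the KMS condition reads

$$\big\langle\big((1+e^{-\beta\mathcal L_0})A\big)B\big\rangle=\langle\{A,B\}\rangle .$$

This determines all even moments recursively, and the quasi-free Fermi–Dirac state satisfies it. An even perturbation preserves evenness of KMS states. This proves the first claim.

Let $F$ be defined like $G_m$, with $j^a(t)$ in place of $\gamma^a(t)$. Equation (5.1) with $\delta=\partial^b$ gives $F=S_j\mathcal G_m$ and $G_m=S_\gamma\mathcal G_m$. Equation (5.2) gives $G_m=\mathcal G_m+\mathcal G_mF$. Both $\mathcal G_m$ and $G_m$ have strictly negative imaginary part and are therefore invertible. This yields (5.5).

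For (5.6), complete the odd elements in the scalar product $\langle\{A^*,B\}\rangle_m$. The resulting space contains $\mathfrak h$, and the perturbed dynamics is a unitary group $e^{-it\mathcal L}$ on it. Let $Q$ project onto $\mathfrak h^\perp$. Define maps on $\mathbb C^{2\ell}$ by $\iota e_a=\gamma^a$ and $\mathsf je_a=j^a$.

On the domain of $\mathcal L_0$ we have $\mathcal L=\mathcal L_0+\mathsf j\iota^*$. Also $(1-Q)\mathsf j=\iota\iota^*\mathsf j$, because a linear field that anticommutes with $\gamma$ anticommutes with $j$. So $\mathcal L$ has the bounded off-diagonal block $Q\mathsf j\iota^*$ and a self-adjoint block $\mathcal L_1$ on $\mathfrak h^\perp$. Since $G_m^{\mathsf T}=\iota^*(z-\mathcal L)^{-1}\iota$, the Schur complement formula gives

$$\Sigma_m^{\mathsf T}=\iota^*\mathsf j+\mathsf j^*Q(z-\mathcal L_1)^{-1}Q\mathsf j .$$

This is (5.6). ∎

## 6 Proof of Theorem 3.1

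In this section we write $\omega=\omega_d$ and $\Gamma_{uw}=\Gamma(T)_{uw}$. We denote the GNS vector by $\Omega$.

### 6.1 A Covariance Formula

Take a second, anticommuting copy $\gamma'$ of the fields. Define $P_r$ by substituting $r\gamma+\sqrt{1-r^2}\,\gamma'$ for $\gamma$ and then taking the partial expectation over $\gamma'$ in the even state $\omega$. This is a homomorphism followed by a conditional expectation. Thus $P_r$ is a contraction, and $\partial_uP_r=rP_r\partial_u$.

For $A$ and $B$ of definite parity,

$$\omega(AB)-\omega(A)\omega(B)=\pm\int_0^1\sum_{u,w}\Gamma_{uw}\,\omega\big(P_r(\partial_uA)\,\partial_wB\big)\,dr, \tag{6.1}$$

with the plus sign for odd $A$. Indeed, for monomials, $\omega(P_r(A)B)$ is the Wick sum with a factor $r$ for each pair joining $A$ to $B$. Differentiating in $r$ gives (6.1).

The formula extends to all $A,B$ with $\sum_u(\|\partial_uA\|+\|\partial_uB\|)<\infty$. To see this, apply the tracial conditional expectations onto finite boxes and use dominated convergence. This covers every use below, since $k\in\ell^1$ for fixed $d$.

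### 6.2 The Cavity Fields are Gaussian

**Lemma 6.1.** *Let $A_i=\alpha^0_{t_i}(\gamma^{a_i}(f_i))$, where the $f_i$ are real, may depend on $d$, and satisfy $|f_i|\le k$. For fixed $n$, the difference between $\omega(A_1\cdots A_n)$ and its Wick sum tends to zero, uniformly for bounded times.*

*Proof.* Lemma 4.1 and (4.2) give

$$\|\partial_wA_i\|\le k(w),\qquad \|[A_l,\partial_wA_i]\|\le\sum_{u\ne0}k(u)^2k(u-w)\le\theta k(w),$$

$$\|\partial_y\partial_wA_i\|\le\sum_{u\ne0}k(u)\,k(u-w)\,k(u-y).$$

Put $\kappa=k\star|\Gamma_{\cdot0}|$. Since $\Gamma$ is bounded, Cauchy–Schwarz gives $\|\kappa\|_\infty\le C$ and $\sum k\kappa\le C$. For a matrix polynomial $p$ we have $|p(T)_{u0}|\le C_pk_1(u)$, so

$$\sup_{u\ne0}\kappa(u)\le C_p\theta+C\|\Gamma-p\|_{L^2(\rho_d)} .$$

Polynomials are dense in $L^2(\rho)$. Hence $\sup_{u\ne0}\kappa(u)\to0$.

Odd moments vanish, so let $n$ be even. Apply (6.1) to $A_1$ and $A_2\cdots A_n$, and move each $\partial_wA_l$ to the left of $A_2$. Let $B_l$ be the product with $A_1$ and $A_l$ omitted. We obtain

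$$\omega(A_1\cdots A_n)=\sum_{l=2}^n(-1)^l\omega(Q_lB_l)+O(\theta),\qquad Q_l=\int_0^1\sum_{u,w}\Gamma_{uw}P_r(\partial_uA_1)\,\partial_wA_l\,dr .$$

Here $\omega(Q_l)=\omega(A_1A_l)$. The bounds above give

$$\|\partial_wB_l\|\le k(w),\qquad \|\partial_yQ_l\|\le\sum_{u\ne0}k(u)\kappa(u)k(u-y).$$

A second application of (6.1) yields

$$|\omega(Q_lB_l)-\omega(Q_l)\omega(B_l)|\le\sum_{u\ne0}k(u)\kappa(u)^2\to0 .$$

This is Wick's recursion up to $o(1)$, and the lemma follows by induction. ∎

Let $\mathcal G_d=\langle\!\langle\phi_0,\phi_0\rangle\!\rangle$ be the Green function of the cavity field. It is a Weiss field, and we denote its self-energy by $\Sigma_d$. Expand (4.7) and (3.3) in their Dyson series. Lemma 6.1 and dominated convergence give

$$\omega(A_0)-\langle A\rangle_{\mathcal G_d}\to0\qquad\text{for every history }A. \tag{6.2}$$

### 6.3 The Self-energy is Local

Set $\mathbf F_{xy}=\langle\!\langle j_x,\gamma_y\rangle\!\rangle$ and $\mathbf E=\mathbf F-\Sigma_d*\mathbf G$. By (4.3), the Fourier transforms of $\mathbf G$, $\mathbf F$ and $\mathbf E$ are bounded uniformly in $q$ and $d$.

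**Lemma 6.2.** *For all $t,s$, we have $\widehat{\mathbf E}^\gtrless(\cdot\,;t,s)\to0$ in $L^2(dq)$.*

*Proof.* Let $f=f_d$ be real with $|f|\le k$. As in (6.2), compare $\phi_0(t)$ and $\alpha^0_s(\gamma(f))$ with the Gaussian family that has the same covariance. The first identity in (5.3) gives

$$\sum_y\mathbf E^\gtrless_{0y}(t,s)f(y)\to0. \tag{6.3}$$

By linearity this also holds for complex $f$.

We claim that, for every $\eta>0$ and all large $d$, each entry $X(y)$ of $\mathbf E^\gtrless_{0y}$ can be written as

$$X=X'+e,\qquad |X'|\le k,\qquad \|\hat e\|_{L^1}\le C\eta, \tag{6.4}$$

where $k$ may depend on $\eta$. Given this, (6.3) implies

$$\|X\|_2^2=\langle X',X\rangle+\langle\hat e,\hat X\rangle\le o(1)+C\eta,$$

which proves the lemma.

By linearity and translation invariance, it suffices to prove (6.4), uniformly for bounded times, for $X(y)=\omega(AB_y)$. Here $A=\alpha_t(o_0)$ and $B_y=\alpha_s(o'_y)$, with $o,o'$ odd.

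Write $\Gamma=p+c$, where $p$ is a polynomial and $\|c\|_{L^4(\rho)}<\eta$. Insert this into (6.1). The contribution $X'$ of $p$ is bounded by $k\star k\star k\le k$. The rest is

$$e(y)=\int_0^1\sum_w\langle\Xi_w,\partial_wB_y\,\Omega\rangle\,dr,\qquad \Xi_w=\sum_u\overline{c(T)_{uw}}\,P_r(\partial_uA)^*\Omega .$$

With constants independent of $p$, and for large $d$,

$$\sum_w\|\Xi_w\|^2\le\sum_{u,u'}\big|(cc^*)(T)_{uu'}\big|\,k(u)k(u')\le C\|c\|^2_{L^4(\rho_d)}\le C\eta^2 .$$

The function $K(y-y')=\sum_w\langle\partial_wB_y\Omega,\partial_wB_{y'}\Omega\rangle$ is positive definite, and $K(0)\le\|k\|_2^2\le C$. For finitely supported $f$, Bochner's theorem therefore gives

$$\sum_w\Big\|\sum_yf(y)\,\partial_wB_y\Omega\Big\|^2\le C\|\hat f\|_\infty^2 .$$

Hence $|\sum_yf(y)e(y)|\le C\eta\|\hat f\|_\infty$, which proves (6.4). ∎

### 6.4 Proof of the Theorem

By (3.1), $i\partial_t\mathbf G^\gtrless=h\mathbf G^\gtrless+\mathbf F^\gtrless$, and $\mathbf G^-(s,s)=-i$. Formula (6.1) with $A=\gamma_x$ gives

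$$\mathbf G^>(0,s)=\Gamma(T)\mathbf G^-(0,s),\qquad \mathbf G^<(0,s)=(\Gamma(T)-1)\mathbf G^-(0,s).$$

Solve the equation for $\mathbf G^-$ backwards from time $s$ to time $0$. Then solve the equations for $\mathbf G^\gtrless$ forwards from $0$ to $t$. In the notation (3.2), the result is the exact identity

$$\widehat{\mathbf G}(q)=g_{\varepsilon(q)}+g_{\varepsilon(q)}*\widehat{\mathbf F}(q).$$

Put $G^d_\varepsilon=(1-g_\varepsilon*\Sigma_d)^{-1}*g_\varepsilon$. This kernel is bounded uniformly in $\varepsilon$ and $d$. By Lemma 6.2 and dominated convergence in the time integrals,

$$\widehat{\mathbf G}(q)-G^d_{\varepsilon(q)}=G^d_{\varepsilon(q)}*\widehat{\mathbf E}(q)\to0\quad\text{in }L^2(dq). \tag{6.5}$$

Since $\|\dot\phi_0\|\le C$, every subsequence of $(\mathcal G_d)$ has a further subsequence that converges locally uniformly to a Weiss field $\mathcal G$. By Lemma 5.2, $G^d_\varepsilon\to G_\varepsilon$ uniformly in $\varepsilon$. The limit is bounded and piecewise continuous in $\varepsilon$.

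Integrate (6.5) over $q$ and use (6.2). This shows that $\mathcal G$ solves (3.4). By Lemma 5.3 the whole sequence converges. Statements (a) and (b) are now (6.2) and (6.5). ∎

## 7 Proof of Theorems 3.2 and 3.3

### 7.1 The Limiting System

Consider the C\*-algebra of bounded sequences of observables indexed by $d$, modulo sequences that tend to zero in norm. Let $\mathcal B$ be the subalgebra generated by the sequences

$$\alpha_t(\gamma^a_x),\qquad M^{ab}_{xy}(t,s)=\theta^{-|x-y|}\{\alpha_t\gamma_x^a,\alpha_s\gamma_y^b\},\qquad x,y\in\mathbb Z^\infty,\quad t,s\in\mathbb R .$$

By (4.1) and (4.5), for bounded times,

$$\|M_{xy}(t,s)\|\le C\lambda^{|x-y|}/(x-y)! . \tag{7.1}$$

The first two time derivatives of $M_{xy}$ obey the same bound. This follows from (3.1) and (4.2), because $[j_x,H]$ is a fixed polynomial in $\gamma_x$ and $(T\gamma)_x$. By (4.3), the first two derivatives of $\alpha_t(\gamma_x)$ and $\phi_x(t)$ are also bounded uniformly in $d$.

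Thus $\mathcal B$ is separable, and $\alpha_t$ acts on it strongly continuously. Along a subsequence, $\omega_d$ converges on $\mathcal B$ to an even state $\omega$. This is a $\beta$-KMS state, since the KMS condition smeared in time passes to the limit. By (4.7), the cavity evolutions also act on $\mathcal B$.

**Lemma 7.1.** *The elements $\{\phi^a_x(t),\phi^b_x(s)\}$ are central in $\mathcal B$.*

*Proof.* Since $\alpha^x_s$ is an automorphism, we may take $s=0$. Call the anticommutator $Z$. By (4.6),

$$\|[Z,\gamma_w]\|\le\sum_{u\ne x}k(u-x)^2k(u-w)\le\theta k(w-x).$$

By (4.5), the same bound holds for $\alpha_{-r}(Z)$. So $Z$ commutes in $\mathcal B$ with all $\alpha_r(\gamma_w)$. Applying (4.6) with $E=\alpha_{-r}(Z)$ and $X=\emptyset$ gives $\|[Z,M_{yy'}(r',r)]\|=O(\theta)$. ∎

Let $\mathcal Z$ be the commutative C\*-algebra generated by these elements. Its spectrum carries the probability measure $\mathbb P$ induced by $\omega$. Disintegrate $\omega$ as

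$$\omega(ZA)=\int Z(\xi)\,\omega_\xi(A)\,\mathbb P(d\xi),\qquad Z\in\mathcal Z,\ A\in\mathcal B.$$

For $Z\ge0$ in $\mathcal Z$, the functional $\omega(Z\,\cdot)$ is positive, even and KMS. By separability, almost every $\omega_\xi$ is therefore an even KMS state, and $\mathcal Z$ acts by scalars in its GNS representation.

### 7.2 Proof of Theorem 3.2(a)

Fix such a $\xi$. The evolutions $\alpha$ and $\alpha^x$ agree on the center, and $\omega_\xi$ is $\alpha$-invariant. So the scalars $\{\phi^a_x(t),\phi^b_x(s)\}$ depend only on $t-s$. They form a real, continuous, positive definite matrix function. By Bochner's theorem, it is the Fourier transform of a measure $m_x(\xi)$. The identity $i\dot\phi_x(0)=(h\gamma)_x$ gives the moments required of a Weiss measure.

Let $\mathcal C_x\subset\mathcal B$ be generated by the $\phi_x(t)$. By (4.7), it is $\alpha$-invariant and is also generated by the $\alpha_t(\gamma_x)$. Its GNS image is a representation of $\mathcal C_{m_x}$ in which $\alpha$ is the impurity dynamics. By the uniqueness in Lemma 5.4, $\omega_\xi$ restricts to $\langle\cdot\rangle_{m_x}$.

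More generally, let $N\in\mathcal B$ be even and commute with $\mathcal C_x$. Then

$$\omega_\xi(NA)=\omega_\xi(N)\,\langle A\rangle_{m_x}\qquad(A\in\mathcal C_x). \tag{7.2}$$

To see this, we may assume $N\ge0$. The functional $\omega_\xi(N\,\cdot)$ is positive and even on $\mathcal C_x$. It is KMS because, for analytic $B\in\mathcal C_x$,

$$\omega_\xi(NA\,\alpha_{i\beta}B)=\omega_\xi(BNA)=\omega_\xi(NBA).$$

Uniqueness then gives (7.2).

For $x\ne y$, the algebras $\mathcal C_x$ and $\mathcal C_y$ commute in the graded sense, since $k(x-y)\to0$. Repeated use of (7.2), followed by integration over $\xi$, proves (a). ∎

### 7.3 Proof of Theorem 3.2(b)

By translation invariance it suffices to prove (3.6) at the origin. Write

$$M_x(t)=M_{x0}(t,0),\qquad F^{ab}_x(t)=\theta^{-|x|}\{\alpha_tj^a_x,\gamma^b_0\}.$$

**Locality of the self-energy.** Apply Lemma 5.1 to the cavity at $x$, with $\delta=\theta^{-|x|}\partial^b_0$. The element $N(s)=\delta\phi_x(s)$ is bounded, by (4.1) and (4.5). It belongs to $\mathcal B$, as one sees by applying $\delta$ termwise to the Dyson series in $\alpha_r(W_x)$. By (4.6),

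$$\|[\phi_x(r),N(s)]\|\le\theta^{-|x|}\sum_{u\ne x}k(x-u)^2k(u)=O(\theta).$$

So (5.1) holds exactly in $\mathcal B$, and its expectation factorizes by (7.2).

Let $\circ$ denote the causal time convolution with a given Laplace transform, and put $\Sigma_x=\Sigma_{m_x}$. We have shown that

$$\omega_\xi(M_x)=S_\gamma\circ\omega_\xi(N),\qquad \omega_\xi(F_x)=S_j\circ\omega_\xi(N).$$

By (5.5),

$$\omega_\xi(F_x)=\Sigma_x\circ\omega_\xi(M_x). \tag{7.3}$$

**The lattice equation.** For finite $d$, equation (3.1) reads

$$i\dot M_x=J\Big(\sum_{\substack{u\sim x\\|u|<|x|}}M_u+\mathrm{Av}_d(x)-\mu M_x\Big)+F_x,\qquad \mathrm{Av}_D(x):=\frac1{2D}\sum_{\substack{u\sim x,\ u\in\mathbb Z^D\\|u|>|x|}}M_u . \tag{7.4}$$

Let $x\in\mathbb Z^D$ with $D\le d$. We claim that, entrywise in the GNS space of $\omega_d$,

$$\|(\mathrm{Av}_d(x)-\mathrm{Av}_D(x))\Omega\|\le C(1+|x|)\,b_x\,D^{-1/2},\qquad b_x=C\lambda^{|x|+1}/x! . \tag{7.5}$$

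By (7.1), each $M_u$ in these averages has norm at most $b_x$. The axes with $x_i\ne0$ contribute at most $|x|b_x/D$. The other axes contribute $\sum c_i\Psi_i$, where

$$\Psi_i=\tfrac12(M_{x+e_i}+M_{x-e_i})\Omega,\qquad c_i=d^{-1}-D^{-1}1_{i\le D}.$$

Here $\sum c_i^2\le1/D$ and $|\sum c_i|\le|x|/D$. By permutation invariance, $\|\Psi_i\|$ is independent of $i$, and $\langle\Psi_i,\Psi_l\rangle$ is the same for all $i\ne l$. Consequently

$$\Big\|\sum c_i\Psi_i\Big\|^2\le2b_x^2\sum c_i^2+b_x^2\Big(\sum c_i\Big)^2 ,$$

which proves (7.5).

Fix $D$ and let $d\to\infty$. For $x\in\mathbb Z^D$ define

$$Y_x(t)=(2D)^{-|x|/2}\,\omega_\xi(M_x(t)).$$

By (7.1) and the lower bound in (4.1), used in dimension $D$, we have $Y(t)\in\ell^2(\mathbb Z^D)$. Combine (7.3)–(7.5) with the inequality $\mathbb E|\omega_\xi(A)|^2\le\omega(A^*A)$. Using (4.1) again to sum over $x$, we obtain

$$i\dot Y=h_DY+\boldsymbol\Sigma\circ Y+r,\qquad Y(0)=\delta_0,\qquad \mathbb E\|r(t)\|_2^2\le C/D .$$

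Let $\mathcal U_D(t)$ be the propagator of this equation for $r=0$. It is the compression of a unitary group, obtained by attaching to each site the space $L^2(\sigma_x)$ from (5.6). Thus $\|\mathcal U_D(t)\|\le1$, and

$$-i\int_0^\infty e^{izt}\,\mathcal U_D(t)\,dt=(z-h_D-\boldsymbol\Sigma(z))^{-1}.$$

Duhamel's formula gives $\mathbb E|Y_0(t)-\mathcal U_D(t)_{00}|^2\le C/D$ on bounded time intervals. By part (a), $Y_0^{ab}(t)=\langle\{\gamma^a(t),\gamma^b\}\rangle_{m_0}$, which is bounded uniformly in $t$. Taking Laplace transforms proves (3.6). ∎

### 7.4 Proof of Theorem 3.3

We show that any two random solutions $(m_x)$ and $(m'_x)$ of (3.6) on a common probability space coincide. In this subsection, constants depend only on $\ell$, and $\delta$ denotes the difference between the two solutions.

We evaluate all functions at $z=i\nu$, with $\nu=(2l+1)\pi/\beta>0$. These values determine a Stieltjes transform, since $\sum1/\nu=\infty$. Up to sign, they and their adjoints are the Fourier coefficients of the corresponding imaginary-time covariance.

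As in Lemma 5.2, the difference of two imaginary-time Gaussian moments is at most the sum, over all pairs, of the differences of their covariances. This uses convexity and the bound on correlations quoted in Section 5.3.

**Weak coupling.** Let $\beta\|W\|$ be small, and put

$$\eta=\operatorname{ess\,sup}\,\sup_{x,\nu}|\delta\Sigma_x|.$$

By (5.6), $|\Sigma_x|\le C\|W\|$, so $\eta$ is finite. The resolvent identity in (3.6) gives $|\delta G_x|\le\eta\nu^{-2}$. Since $\mathcal G=(1+G\Sigma)^{-1}G$, we also have $|\delta\mathcal G_x|\le C\eta\nu^{-2}$. Summing the Fourier series, the two imaginary-time Weiss covariances differ by at most $C\beta\eta$.

The KMS condition gives

$$S_j^{ab}(i\nu)=\langle\partial^bj^a\rangle+\int_0^\beta e^{i\nu s}\langle j^a(-is)j^b\rangle\,ds .$$

Expand these expectations in $W$. The normalizing series is at least $1/2$, so $|S_j|\le C\|W\|$ and $|\delta S_j|\le C\|W\|\beta\eta$. By (5.5), $\eta\le C\beta\|W\|\eta$. Hence $\eta=0$.

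**High temperature.** Let $\beta$ be small and $W$ arbitrary. Split $\mathfrak h$ into the span of $\gamma$ and its orthogonal complement, the bath. The moment conditions on $m$ give

$$i\dot\phi(0)=-\mu J\gamma+J\chi,$$

where the $\chi^a$ are orthonormal bath fields. Thus $\mathcal G_m=(z+\mu J-\Delta)^{-1}$, where $\Delta$ is the Green function of $J\chi$ in the decoupled bath. In particular, $|\Delta|\le1/\nu$.

The impurity dynamics is the perturbation of the decoupled dynamics by $\gamma\cdot J\chi$. Expand in this bounded coupling. Each term is a one-site thermal correlation times a Gaussian bath moment, and both are bounded by $1$ regardless of $W$ and $\mu$. In imaginary time this gives

$$\sup_s|\delta G(s)|\le C\beta\int_0^\beta|\delta\Delta(s)|\,ds.$$

Let $\|\cdot\|_*$ be the $\ell^2$ norm in $\nu$, and now put $\eta=\operatorname{ess\,sup}\sup_x\|\delta\Delta_x\|_*<\infty$. Parseval's identity gives $\|\delta G_x\|_*\le C\beta^2\eta$. Therefore

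$$L_x:=(z+\mu J-\Sigma_x)^{-1}=(1+G_x\Delta_x)^{-1}G_x\qquad\text{satisfies}\qquad\|\delta L_x\|_*\le C\beta^2\eta. \tag{7.6}$$

Let $K$ be the restriction of $TJ$ to $\mathbb Z^D\setminus\{0\}$. Put $b=TJ\delta_0$ and $R=(L^{-1}-K)^{-1}$, so that $\|R\|\le1/\nu$. By the Schur complement formula, (3.6) says that $b^*Rb\to\Delta_0$. The resolvent identity gives

$$\delta R=(1+RK)\,\delta L\,(1+KR').$$

Let $w(x)=(1+|x|)^{1/2}$. A site with $|x|=n+1$ has at most $n+1$ inward neighbors, and every site has at most $2D$ outward neighbors. So $K$ has norm at most $\sqrt{n+1}$ between the shells $n$ and $n+1$. It follows that $Kw^{-1}$ and $[w,K]$ are bounded uniformly in $D$. From $wR=Rw+R[w,K]R$ we get $\|KRb\|\le C/\nu$, and the same holds for $R^*$ and $R'$.

Since $\sum\nu^{-2}\le C$, the weights

$$a_y=\sup_\nu\big|((1+KR^*)b)_y\big|\,\big|((1+KR')b)_y\big|$$

satisfy $\sum_ya_y\le C$. By (7.6),

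$$\|b^*\,\delta R\,b\|_*\le\sum_ya_y\|\delta L_y\|_*\le C\beta^2\eta .$$

Let $D\to\infty$ along an almost surely convergent subsequence and apply Fatou's lemma. The same argument works at every site, so $\eta\le C\beta^2\eta$. Hence $\eta=0$.

**Conclusion.** In both cases $m_x=m'_x$ for all $x$, almost surely. Comparing the solution from Theorem 3.2 with an independent copy shows that it is deterministic. Comparing it with its translates shows that it is constant. Constant solutions of (3.6) are exactly the solutions of (3.5). This proves existence and uniqueness for (3.5), and it shows that all subsequential limits agree. ∎
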